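\documentclass[12pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}{\longleftrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}

\title{Continuity of the phase transition for the four-state Potts model
on periodic planar lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the four-state Potts model and its random-cluster representation
on an arbitrary biperiodic planar graph, with arbitrary periodic ferromagnetic
couplings. We prove that the free and wired random-cluster measures always
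coincide, so that there is no latent heat, and that the critical
susceptibility is infinite. If the graph has the symmetries of the square
lattice and the couplings are constant, the critical magnetization vanishes
and the box-crossing property holds. Such results were known only for
isoradial, hence integrable, weights. The proof has two ingredients:
\begin{itemize}[noitemsep]
\item a four-point inequality for loops, valid on every planar graph, which we
deduce from a Lee--Yang theorem;
\item the absence of infinite loops in translation-invariant states, including
states which are not known to be positively associated.
\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Duminil-Copin, Sidoravicius and Tassion \cite{DST} proved that the
random-cluster model on $\Z^2$ has a continuous phase transition for
$1\le q\le4$. The transition is discontinuous for $q>4$ \cite{DGHMT}, so that
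$q=4$ is the borderline case. Much more is now known on $\Z^2$. Glazman and
Lammers \cite{GL} gave a second proof of continuity, and conformal invariance
is established in the recent preprints \cite{ADHLM} for $q=4$ and \cite{OAI}
for $1\le q\le4$.

The order of the transition is expected to be the same on all periodic planar
lattices. Duminil-Copin, Li and Manolescu \cite{DLM} proved this for
\emph{isoradial} graphs with their isoradial weights, and Hansen and Manolescu
\cite{HM} showed that these models share their large-scale geometry. Isoradial
weights are special: they are the ones compatible with the star-triangle
transformation. Among lattices with constant couplings, they cover only the
square, triangular and hexagonal ones. They do not cover the kagome, dice or
Union Jack lattices, nor $\Z^2$ with generic periodic couplings. For $q=2$,
general lattices can be handled by free-fermion methods \cite{Li,CD}. For
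$q>2$ the transition is known to be sharp \cite{DRT}, and on symmetric lattices
there is a precise alternative between a continuous and a discontinuous
behavior \cite{DT}. To our knowledge, this alternative has not been decided on
any non-isoradial lattice, apart from those obtained from isoradial ones by
series and parallel laws.

This article treats the borderline value $q=4$ on general lattices. We use
neither integrability, nor self-duality, nor the value of the critical point.

\subsection{Definition of the models and main statements}

\subsubsection{The Potts model}

A \emph{lattice} is a connected graph $\G=(\mathbb V,\mathbb E)$, embedded in
the plane without crossings, which is invariant under translations by $\Z^2$
and has finitely many vertices and edges up to translation. We fix a vertex $o$
and translation-invariant couplings $J_e>0$. The lattice is
\emph{square-symmetric} if the origin is a vertex and $\G$ is invariant under
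the rotation by $\pi/2$ and the reflections in the two axes.

The four-state Potts model at inverse temperature $\beta>0$ gives to a coloring
$\sigma$ with values in $\{1,2,3,4\}$ the weight
$\exp(\beta\sum_{e=uv}J_e\one_{\sigma_u=\sigma_v})$. Write $\mu^0_\beta$ and
$\mu^{(i)}_\beta$ for the infinite-volume measures with free and monochromatic
boundary conditions. The critical point $\beta_c\in(0,\infty)$ is the infimum of
the $\beta$ for which $\mu^{(i)}_\beta[\sigma_o=i]>\frac14$.

\begin{theorem}[Continuity for four colors]\label{thm:Potts}
For every lattice and all periodic couplings:
\begin{enumerate}[label=\rm(\roman*),noitemsep]
\item For every edge $uv$, the probabilities $\mu^0_\beta[\sigma_u=\sigma_v]$
and $\mu^{(i)}_\beta[\sigma_u=\sigma_v]$ are equal, and they are continuous in
$\beta$. In particular there is no latent heat.
\item $\sum_{u\in\mathbb V}\big(\mu^0_{\beta_c}[\sigma_o=\sigma_u]-\frac14\big)=\infty$.
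\item If $\G$ is square-symmetric and $J$ is constant, then
$\mu^{(i)}_{\beta_c}[\sigma_o=i]=\frac14$.
\end{enumerate}
\end{theorem}

\subsubsection{The random-cluster model}

Set $x_e=\frac12(e^{\beta J_e}-1)$. On a finite graph $G=(V,E)$, the free
random-cluster measure with $q=4$ gives to $\omega\in\{0,1\}^E$ a probability
proportional to
\[
4^{k(\omega)}\prod_{e\in E}(2x_e)^{\omega_e},
\]
where $k(\omega)$ is the number of clusters. The measure $\phi^\xi_G$ with
boundary conditions $\xi$ is defined in the usual way. We write $\phi^0_\beta$
and $\phi^1_\beta$ for the free and wired measures on $\G$. The labels in the
next statement are those of the five characterizations of a continuous
transition in \cite{DST}.

\begin{theorem}[Continuity for cluster-weight $4$]\label{thm:RCM}
For every lattice and all periodic couplings, there exists $c>0$ such that:
\begin{description}[noitemsep]
\item[P2] (Uniqueness) $\phi^0_\beta=\phi^1_\beta$ for every $\beta>0$.
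\item[P3] (Infinite susceptibility)
$\sum_{|u-o|\le n}\phi^0_{\beta_c}[o\lr u]\ge c\log n$ for every $n\ge1$.
\item[P4] (No exponential decay)
$\phi^0_{\beta_c}[o\text{ is connected to distance }n]\ge c/n^2$ for every
$n\ge1$.
\end{description}
If $\G$ is square-symmetric and $J$ is constant, then in addition:
\begin{description}[noitemsep]
\item[P1] (No infinite cluster) $\phi^1_{\beta_c}[o\lr\infty]=0$.
\item[P5] (Box crossing) For every $\alpha>0$, the probability at $\beta_c$ of a
horizontal crossing of $[0,\alpha n]\times[0,n]$, under
$\phi^\xi_{[-n,(\alpha+1)n]\times[-n,2n]}$, is bounded away from $0$ and $1$,
uniformly in $n$ and $\xi$.
\end{description}
\end{theorem}

\subsubsection{A four-point inequality}

A configuration on a planar graph can be drawn as a family of loops separating
the clusters from the dual clusters. The loops are made of \emph{corners}, which
are the edges of the medial graph (see Section~\ref{sec:loops}). Give each loop
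an independent uniform sign, let $\tau_a$ be the sign of the loop through the
corner $a$, and set
\[
\la a_1\cdots a_k\ra=\mathbf E[\tau_{a_1}\cdots\tau_{a_k}].
\]
Write $a\sim b$ if $a$ and $b$ are on the same loop. Then
$\la ab\ra=\mathbf P[a\sim b]$ and
$\la a_1a_2a_3a_4\ra\ge\mathbf P[a_1\sim a_2,\,a_3\sim a_4]$.

\begin{theorem}[Four-point inequality]\label{thm:four}
Consider the random-cluster measure with $q=4$ on a finite planar graph, with
arbitrary positive edge-weights. For any four corners,
\begin{equation}\label{eq:four}
\Big|\sqrt{\la a_1a_2a_3a_4\ra}-\sqrt{\la a_1a_2\ra\la a_3a_4\ra}\Big|
\le\sqrt{\la a_1a_3\ra\la a_2a_4\ra}+\sqrt{\la a_1a_4\ra\la a_2a_3\ra}.
\end{equation}
\end{theorem}

Informally, two distant regions can be correlated only if a single loop is
likely to visit both. This is incompatible with a mixture of two phases in which
all loops are finite, and {\bf P2} will follow once infinite loops are excluded.

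The Lee--Yang theorem behind \eqref{eq:four} is due to Asano \cite{Asa} and to
Suzuki and Fisher \cite{SF}, in the language of Heisenberg and ferroelectric
models. The passage from zeros to a quadratic inequality is the easy half of a
criterion of Br\"and\'en \cite{Bra}. The result is a relative of the
inequalities of Lebowitz \cite{Leb} and Newman \cite{New75}, and we iterate it
in the manner of Simon \cite{Sim}. The use of non-coexistence for height
functions goes back to Sheffield \cite{She} and is central in \cite{GL}.

\begin{remark}
Two natural extensions are \emph{not} proved here. First, we expect
Theorem~\ref{thm:RCM} to hold for all $1\le q\le4$. Our Lee--Yang argument needs
the loop weight $\sqrt q$ to equal $2$, so the three-state model remains open on
non-isoradial lattices. Second, we expect {\bf P1} to hold without symmetry. We
obtain it through \cite{DT}, which assumes square symmetry. On a general lattice
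we only get that the unique critical measure cannot have both an infinite
cluster and an infinite dual cluster.
\end{remark}

\section{Preliminaries}

\subsection{Graph notation}

The \emph{sites} of $\G$ are its vertices, edges and faces. We represent each of
them by a point, in a periodic way. For an integer $R$, let $\Lambda_R$ be the
set of sites in $[0,R)^2$. Let $T_z$ be the translation by $z\in\Z^2$, and for a
function $F$ of the configuration set
\[
F_R=\sum_{z\in\{0,\dots,R-1\}^2}F\circ T_z .
\]
The torus $\G/n\Z^2$ is denoted by $\G_n$. The constants $c,C>0$ depend only on
the lattice and on the weights $x_e$, and may change from line to line.

\subsection{Background on the random-cluster model}\label{sec:background}

The following facts are proved for $\Z^d$ in \cite[Chapter 4]{Gri}, and the
proofs are the same for periodic weights.

The measures $\phi^0_\beta\le\phi^1_\beta$ are translation-invariant, ergodic
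and satisfy the FKG inequality. The first is left-continuous in $\beta$ and the
second is right-continuous. Let $\mathcal A_e$ be the event that the endpoints
of $e$ are connected without using $e$. Under either measure, conditionally on
the other edges, $e$ is open with probability
\begin{equation}\label{eq:edge}
p_e=\frac{2x_e}{1+2x_e}\ \text{ on }\mathcal A_e,\qquad
p'_e=\frac{2x_e}{4+2x_e}<p_e\ \text{ on }\mathcal A_e^c.
\end{equation}
The pressure of the model with weights $x_ee^\delta$ is convex in $\delta$. Its
left and right derivatives at $\delta=0$ are $m^0$ and $m^1$, where
$m^i=\sum_{e\in\Lambda_1}\phi^i_\beta[\omega_e]$, and $m^0=m^1$ if and only if
$\phi^0_\beta=\phi^1_\beta$.

We also use two general results on a translation-invariant bond percolation
$\omega$ on a lattice, with dual $\omega^*$.
\begin{description}
\item[Uniqueness \cite{BK}.] Suppose that $\omega$ has finite energy, meaning
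that the laws of $\omega\cup\{e\}$ and $\omega\setminus\{e\}$ are absolutely
continuous with respect to that of $\omega$, for every $e$. Then $\omega$ and
$\omega^*$ each have at most one infinite cluster.
\item[Non-coexistence {\cite{She}, \cite[Theorem 1.5]{DRT}}.] If $\omega$
satisfies the FKG inequality, it is impossible that, almost surely, $\omega$ and
$\omega^*$ both have exactly one infinite cluster.
\end{description}

\subsection{Loops and height functions}\label{sec:loops}

\paragraph{Loops.}
A \emph{corner} is an angular sector between two consecutive edges at a vertex
$u$. It lies in a face $f$. We write $a=(u,f)$ and regard $a$ as located at $u$.
Orient it counterclockwise around $u$, so that it leaves one edge and enters the
next. An edge $e=uv$ is then entered by two corners $a,a'$ and left by two
corners $b,b'$, where $a,b$ are at $u$ and $a',b'$ are at $v$. Set
\begin{equation}\label{eq:switch}
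a\to b,\ a'\to b'\ \text{ if $e$ is closed},\qquad
a\to b',\ a'\to b\ \text{ if $e$ is open}.
\end{equation}
The orbits of this map are the \emph{loops}. Along a loop, the vertices stay in
one cluster and the faces stay in one dual cluster. Changing the state of an
edge merges two loops or splits one.

On a finite planar graph, Euler's formula shows that the number of loops is
$\ell(\omega)=2k(\omega)+|\omega|-|V|$. The random-cluster measure is therefore
the \emph{loop measure}
\begin{equation}\label{eq:loop}
\mathbf P[\omega]\ \propto\ 2^{\ell(\omega)}\prod_e x_e^{\omega_e}.
\end{equation}
We also use \eqref{eq:loop} on the torus $\G_n$, with weights $x_ee^\delta$, and
call it $\mathbf P_{n,\delta}$. Closing $O(n)$ edges makes the torus planar.
Hence $n^{-2}$ times the logarithm of the partition function converges to a
limit $\Pi(\delta)$, which is the pressure above up to an additive constant.

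A configuration on $\G$ has an infinite loop if and only if it has both an
infinite cluster and an infinite dual cluster. By
Section~\ref{sec:background}, all loops are finite under $\phi^0_\beta$ and
$\phi^1_\beta$. When all loops are finite, a vertex (resp.\ a face) is in an
infinite cluster (resp.\ dual cluster) exactly when no loop surrounds it.

\paragraph{Height functions.}
Call a vertex and a face adjacent if they share a corner, and call an edge
adjacent to its endpoints and to the faces on its two sides. A \emph{height
function} is an integer-valued function $h$ on the sites which is even on
vertices, odd on faces, and differs by at most $1$ between adjacent sites. The
maximum and the minimum of two height functions are height functions. Set
\[
\omega_e=\one_{h(e)\text{ is even}},\qquad
\tau_a=h(f)-h(u)\quad\text{for }a=(u,f).
\]
If $e$ is open its endpoints have height $h(e)$, and if it is closed its two
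faces have height $h(e)$. So $h$ is constant on clusters and on dual clusters,
and $\tau$ is constant on loops. Conversely, a configuration on $\G$ together
with a sign for each loop determines $h$ up to an even constant. This is the
correspondence of Baxter, Kelland and Wu \cite{BKW} at $q=4$, with the edges
included among the sites. The \emph{flat} height function $h_0$ equals $1$ on
faces and $0$ elsewhere.

Under \eqref{eq:loop} with uniform signs, the pair $(\omega,\tau)$ has weight
$\prod_e x_e^{\omega_e}$, which is a product of single-site weights in $h$. A
measure on height functions is \emph{Gibbs} if, for every finite set $\Lambda$
of sites, the conditional law of $h$ given its values outside $\Lambda$ is
proportional to $W_\Lambda(h)=\prod_{e\in\Lambda}x_e^{\omega_e}$.

\section{Proof of Theorem~\ref{thm:four}}

We prove \eqref{eq:four} for the loop measure \eqref{eq:loop} on any finite
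graph drawn in the plane or on the torus. The next lemma is the Lee--Yang
theorem of \cite{Asa,SF} in our notation.

\begin{lemma}\label{lem:LY}
If $|t_a|<1$ for every corner $a$, then
$\mathbf E\big[\prod_{a:\,\tau_a=-1}t_a\big]\ne0$.
\end{lemma}

\begin{proof}
Attach two variables $y_a,z_a$ to each corner. With the notation of
\eqref{eq:switch}, define for each edge
\[
Q_e=(1+y_az_b)(1+y_{a'}z_{b'})+x_e(1+y_az_{b'})(1+y_{a'}z_b).
\]
Suppose that all variables lie in the open unit disk, and set
$m(y)=(1+yz_b)/(1+yz_{b'})$. Then
\[
Q_e=(1+y_az_{b'})(1+y_{a'}z_{b'})\big[m(y_a)+x_e\,m(y_{a'})\big].
\]
The image of the unit disk under $m$ is a disk or a point, and it avoids $0$. By
convexity, $Q_e\ne0$. Thus $\prod_eQ_e$ has degree one in each variable and has
no zero in the open unit polydisk.

If $A+By+Cz+Dyz$ has no zero for $|y|,|z|<1$, then $A+Dt$ has no zero for
$|t|<1$. Indeed, taking $y=z$ and considering the product of the roots gives
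$A\neq0$ and $|A|\ge|D|$. Apply this contraction to each pair $(y_a,z_a)$ in
turn. It keeps the monomials which contain both variables or neither, and
replaces $y_az_a$ by $t_a$. By \eqref{eq:switch}, the surviving monomials
correspond to a configuration $\omega$ and a union of its loops. The final
polynomial is therefore
\[
\sum_\omega\prod_ex_e^{\omega_e}\prod_{\text{loops }\lambda}
\Big(1+\prod_{a\in\lambda}t_a\Big),
\]
which is a positive multiple of the expectation in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Write $g_{jk}=\la a_ja_k\ra$ and $g=\la a_1a_2a_3a_4\ra$. For $\Re w>0$, the
function $1+w\tau_a$ equals $1+w$ times $t^{\one\{\tau_a=-1\}}$, where
$t=(1-w)/(1+w)$ is in the unit disk. Let the variables of the other corners tend
to $1$. Lemma~\ref{lem:LY} and Hurwitz's theorem show that the nonzero
polynomial $\mathbf E[\prod_j(1+w_j\tau_{a_j})]$ does not vanish when all
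$\Re w_j>0$. Odd moments are zero, so with $w_j=-\mathrm iy_j$ we find that
\[
1-\sum_{j<k}g_{jk}y_jy_k+g\,y_1y_2y_3y_4\ne0
\qquad\text{when all }\Im y_j>0.
\]
Fix $t,\lambda>0$ and let $y_3\to\lambda t$ and $y_4\to t/\lambda$. The limit is
\[
A-t(\alpha_1y_1+\alpha_2y_2)-Dy_1y_2,\qquad
A=1-g_{34}t^2,\quad D=g_{12}-gt^2,\quad
\alpha_j=\lambda g_{j3}+g_{j4}/\lambda.
\]
By Hurwitz's theorem again, it is either identically zero or has no zero with
$\Im y_1,\Im y_2>0$. It vanishes for $y_2=(A-t\alpha_1y_1)/(t\alpha_2+Dy_1)$,
and this real M\"obius map preserves the upper half-plane if
$t^2\alpha_1\alpha_2+AD<0$. Hence $t^2\alpha_1\alpha_2+AD\ge0$, that is,
\[
g+g_{12}g_{34}-\alpha_1\alpha_2\le g\,g_{34}t^2+g_{12}t^{-2}.
\]
The infimum over $t$ gives
$(\sqrt g-\sqrt{g_{12}g_{34}})^2\le\alpha_1\alpha_2$. The infimum of
$\alpha_1\alpha_2$ over $\lambda$ is
$(\sqrt{g_{13}g_{24}}+\sqrt{g_{14}g_{23}})^2$.
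\end{proof}

If loop measures converge weakly to a measure on $\G$ under which all loops are
finite, then the correlations converge, because the loop through a corner is
determined by finitely many edges. So \eqref{eq:four} holds for every such
limit, and in particular for $\phi^0_\beta$.

\section{Absence of infinite loops}

The goal of this section is the following result.

\begin{proposition}\label{prop:finite}
Let $\delta_n\to0$, and let $\nu$ be a subsequential limit of
$\mathbf P_{n,\delta_n}$. Then $\nu$-almost surely all loops are finite.
\end{proposition}

Non-coexistence cannot be applied directly. The measure $\nu$ need not be
ergodic, and its ergodic components need not satisfy the FKG inequality. We will
instead use an infinite loop to build another state, which is both ergodic and
positively associated. The relevant order parameter is
\[
M=\sum_{a=(u,f):\ u\in\Lambda_1}\tau_a .
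\]
It is useful because it is linear in $h$, so that tilting by $M$ preserves
positive association. Let $\mathcal G$ be the set of translation-invariant Gibbs
measures on height functions. Reversing the sign of a finite loop changes $h$ at
finitely many sites and preserves the weights. Hence, for $\rho\in\mathcal G$,
\begin{equation}\label{eq:infinite}
\rho[\tau_a]=\rho[\tau_a\one_{a\text{ is on an infinite loop}}].
\end{equation}

\subsection{Two preliminary lemmas}

\begin{lemma}\label{lem:cones}
\begin{enumerate}[label=\rm(\alph*),noitemsep]
\item For every nonempty $D\subset\R^2$ there are height functions
$\psi_D^-\le h_0\le\psi_D^+$ which equal $h_0$ on $D$ and satisfy
$\pm\psi^\pm_D(s)\ge c\,\mathrm{dist}(s,D)-C$ for every site $s$.
\item If $\rho\in\mathcal G$, then $\rho$-almost surely $h(s)=o(|s|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\kappa=\pm c\,(\mathrm{dist}(\cdot,D)-C)_+$, where $c$ and $C$ are such
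that $\kappa$ varies by at most $1$ between adjacent sites and vanishes at the
sites of $D$ and at their neighbors. Give to a vertex $u$ the even integer in
$(\kappa(u)-1,\kappa(u)+1]$, and to a face $f$ the odd integer in
$(\kappa(f)-1,\kappa(f)+1]$. The heights of an adjacent vertex and face then
differ by exactly $1$. If the endpoints of an edge have the same height, give
this height to the edge. Otherwise its two faces have the same height, and we
use that one. The two choices of sign give $\psi_D^\pm$.

(b) By the ergodic theorem, the density of sites with $|h|>K$ exists almost
surely and tends to $0$ as $K\to\infty$. If $|h(s)|\ge\gamma|s|$, then
$|h|\ge\gamma|s|/2$ at $c\gamma^2|s|^2$ sites within distance $|s|$ of $s$. For
fixed small $\gamma>0$, this can happen for only finitely many $s$.
\end{proof}

For a height function $h$, set $h^D=(h\wedge\psi_D^+)\vee\psi_D^-$. This height
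function lies between $h$ and $h_0$ at each site. It equals $h_0$ on $D$, and it
equals $h$ wherever $|h(s)|\le c\,\mathrm{dist}(s,D)-C$.

Let $g:\mathbb N\to[0,\infty)$ be nondecreasing and unbounded, with $g(1)\le1$.
For $|\ep|\le1$ define
\[
A=\sum_{s\in\Lambda_1}g(|h(s)|),\qquad
B=\sum_{s\in\Lambda_1}\tanh h(s),\qquad
U=M-A+\ep B.
\]
The term $A$ will give tightness and the term $B$ will give ergodicity. Note that
$U$ is bounded above. For $0\le\eta\le1$, let $\rho_{n,\eta}$ be the probability
measure on height functions on $\G_n$ with $|h|\le n$ which is proportional to
$e^{\eta U_n}\prod_ex_e^{\omega_e}$. Let $Z_n(\eta)$ be its partition function.

\begin{lemma}\label{lem:var}
If $\rho\in\mathcal G$ and $\rho[A]<\infty$, then
$\liminf_n\rho_{n,\eta}[U]\ge\rho[U]$ for every $\eta\in(0,1]$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi(0)$. A height function on $\G_n$ is determined by
$(\omega,\tau)$ and by one of its values, so
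$\log Z_n(0)\le\Pi n^2+o(n^2)$. By convexity,
$\eta n^2\rho_{n,\eta}[U]\ge\log Z_n(\eta)-\log Z_n(0)$. It is thus enough to
show that $\log Z_n(\eta)\ge(\Pi+\eta\rho[U])n^2-o(n^2)$. Set
\[
\Xi_R(\eta)=\sum_{h=h_0\text{ off }\Lambda_R}W_{\Lambda_R}(h)e^{\eta U_R(h)}.
\]
Pack $\G_n$ with translates of $\Lambda_R$ separated by corridors of bounded
width, and impose $h=h_0$ outside these translates. Letting $n\to\infty$ and
then $R\to\infty$, we see that it suffices to prove
\begin{equation}\label{eq:box}
\log\Xi_R(\eta)\ge(\Pi+\eta\rho[U])R^2-o(R^2).
\end{equation}

We first note that
\begin{equation}\label{eq:flat}
\log\Xi_R(0)\ge\Pi R^2-o(R^2).
\end{equation}
Indeed, open all the edges within distance $C$ of the complement of $[0,R)^2$,
and choose the others freely. Give the sign $+$ to the loops which come within
distance $2C$ of this complement, and choose the other signs freely. This
produces height functions equal to $h_0$ off $\Lambda_R$, and only $O(R)$ edges
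and loops of the box have been constrained.

Now fix a small $\gamma>0$. Let $\Omega$ be the event that $|h|\le\gamma R$ at
all sites within distance $C$ of $[0,R)^2$. By Lemma~\ref{lem:cones}(b),
$\rho[\Omega]\to1$. Let $D'$ be the complement of $[0,R)^2$, and let $D$ be the
concentric square at distance $C'\gamma R$ from $D'$. Choose the constant $C'$
so that, for $R$ large and $h\in\Omega$, we have $h^D=h$ near the boundary of
$[0,R)^2$ and $h^{D'}=h$ on $D$. The layer $\Lambda_R\setminus D$ contains at
most $C\gamma R^2$ sites.

Let $h\in\Omega$, and let $Z(h)$ be the sum of $W_{\Lambda_R}$ over the height
functions equal to $h$ off $\Lambda_R$. One such function is obtained by
replacing $h$ with $h^D$ in $\Lambda_R$. It is flat on $D$, so \eqref{eq:flat}
applied inside $D$ gives, for $R$ large,
\begin{equation}\label{eq:Zh}
\log Z(h)\ge(\Pi-C\gamma)R^2.
\end{equation}
Next consider the map $h\mapsto h^{D'}$, on the elements of $\Omega$ with
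prescribed values off $\Lambda_R$. It is at most $e^{C\gamma R^2}$-to-one, since
a height has at most three values once a neighboring height is known. It lowers
$\log W_{\Lambda_R}+\eta U_R$ by at most $C\gamma R^2$, since $M$ and $B$ are
bounded and $|h^{D'}|\le\max(|h|,1)$. By the Gibbs property,
\[
\Xi_R(\eta)\ge e^{-C\gamma R^2}Z(h)\,
\rho\big[e^{\eta U_R}\one_\Omega\,\big|\,h\text{ off }\Lambda_R\big].
\]
Insert \eqref{eq:Zh}, average over $h$ and apply Jensen's inequality:
\[
\log\Xi_R(\eta)\ge(\Pi-C\gamma)R^2+\log\rho[\Omega]+\eta\,\rho[U_R\,|\,\Omega].
\]
Since $U$ is bounded above,
$\rho[U_R\one_\Omega]\ge R^2\rho[U]-CR^2\rho[\Omega^c]$. As $\gamma$ is
arbitrary, \eqref{eq:box} follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}

Assume that $\nu$ has an infinite loop with positive probability. We reach a
contradiction in three steps.

\medbreak\noindent
\emph{Step 1: there is $\rho_0\in\mathcal G$ with $\rho_0[M]>0$.}
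Passing to a further subsequence, include the signs $\tau$ in the limit $\nu$.
The measure $\nu$ is invariant under translations and under $\tau\mapsto-\tau$.
It is also preserved by resampling the heights in a finite set $\Lambda$ with
weights $W_\Lambda$. Indeed, this operation is local and involves only height
differences, and it preserves $\mathbf P_{n,\delta_n}$ when $x_e$ is replaced by
$x_ee^{\delta_n}$.

The law of $\omega$ has finite energy, so there is at most one infinite cluster
and at most one infinite dual cluster. When there is an infinite loop, both
exist. In that case normalize $h$ to vanish on the infinite cluster. The
infinite dual cluster then has height $\pm1$. By symmetry, the event $I$ that
there is an infinite loop and that this height is $+1$ has positive probability.
Both $I$ and the normalization are unaffected by translations and by changing
finitely many heights. The law $\rho_0$ of $h$ under $\nu[\,\cdot\,|\,I]$
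therefore belongs to $\mathcal G$. Under $\rho_0$, infinite loops exist and all
have sign $+$, so $\rho_0[M]>0$ by \eqref{eq:infinite}.

\medbreak\noindent
\emph{Step 2: there is an ergodic and positively associated $\rho\in\mathcal G$
with $\rho[M]>0$.}
Choose $g$ growing so slowly that $\rho_0[A]<\frac12\rho_0[M]$, and define
\[
\Psi(\ep)=\sup\big\{\rho'[M-A+\ep B]:\ \rho'\in\mathcal G,\ \rho'[A]<\infty\big\}.
\]
This function is finite and convex, and $\Psi(0)>0$. Fix $\ep$ at which $\Psi$
is differentiable, small enough that $\Psi(\ep)>|\ep|\sup|B|$.

By Lemma~\ref{lem:var}, we can choose $\eta_j\to0$ and $n_j\to\infty$ such that
$\liminf_j\rho_{n_j,\eta_j}[U]\ge\Psi(\ep)$. The expectations of $A$ are then
bounded, so these measures are tight. Let $\rho$ be a subsequential limit. It
belongs to $\mathcal G$ because $\eta_j\to0$. By Fatou's lemma,
$\rho[A]<\infty$ and $\rho[U]\ge\Psi(\ep)$. Thus $\rho$ attains the supremum,
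and $\rho[M]\ge\Psi(\ep)-|\ep|\sup|B|>0$.

Since $M$ is linear in $h$, each $\rho_{n,\eta}$ is a product of single-site
weights restricted to a set closed under $\vee$ and $\wedge$. It is positively
associated by the FKG theorem \cite{FKG}, and so is $\rho$.

We now prove ergodicity. Let $E$ be a translation-invariant event with
$0<\rho[E]<1$. Such an event is almost surely a tail event, so
$\rho[\,\cdot\,|E]$ and $\rho[\,\cdot\,|E^c]$ are in $\mathcal G$
\cite[Chapter 14]{Geo}. Both must attain the supremum. If $\rho'$ attains it,
then $\rho'[B]$ is a subgradient of $\Psi$ at $\ep$, and so equals $\Psi'(\ep)$.
The conditional expectation of $B$ given the invariant $\sigma$-algebra is
therefore constant, and the ergodic theorem gives
$\mathrm{Var}_\rho(B_R)=o(R^4)$.

Association transfers this to all local events, as in \cite{New80}. Let $F$ be
the indicator that $h$ takes prescribed values on a finite set $K$. Let $B'$ be
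a finite sum of translates of $B$ which involves every site of $K$. For $L$
large enough, both $LB'+F$ and $LB'-F$ are increasing. Hence
\[
0\le\mathrm{Cov}_\rho(LB'_R+F_R,\,LB'_R-F_R)
=L^2\,\mathrm{Var}_\rho(B'_R)-\mathrm{Var}_\rho(F_R).
\]
So $F_R/R^2$ converges to a constant for every such $F$, and $\rho$ is ergodic.

\medbreak\noindent
\emph{Step 3: contradiction.}
By \eqref{eq:infinite} and ergodicity, there is an even $k$ such that
$\rho$-almost surely some infinite loop has its vertices at height $k$ and its
faces at height $k+1$. Define a bond percolation by
$\xi_e=\one_{h(e)\le k}$. Both $\xi$ and its dual have an infinite cluster. The
law of $\xi$ is translation-invariant, and it satisfies the FKG inequality
because $\xi$ is a decreasing function of $h$. To contradict
Section~\ref{sec:background}, it remains to check that $\xi$ has finite energy.

Fix an edge $e$. Let $\chi$ be the height function equal to $k$ at $e$ and at
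its endpoints, to $k+2$ at the other vertices, and to $k+1$ elsewhere. Set
$\psi=\chi\vee(k+\psi^+_{\{e\}})$. Then $\psi(e)=k$, and $\psi(e')\ge k+1$ for
every edge $e'\ne e$. Replacing $h$ by $h\wedge\psi$ thus replaces $\xi$ by
$\xi\cup\{e\}$. By Lemma~\ref{lem:cones}, this almost surely changes finitely
many heights. By the Gibbs property, the law of $h\wedge\psi$ is absolutely
continuous with respect to $\rho$.

To close $e$, let $\chi'$ equal $k+1$ at $e$ and at its faces, $k-1$ at the
other faces, and $k$ elsewhere. Set $\psi'=\chi'\wedge(k+2+\psi^-_{\{e\}})$. The
same argument applies to $h\vee\psi'$, which replaces $\xi$ by
$\xi\setminus\{e\}$. \qed

\section{Proofs of Theorems~\ref{thm:Potts} and \ref{thm:RCM}}

\subsection{Proof of {\bf P2}}

Fix $\beta$, drop it from the notation, and assume that $\phi^0\ne\phi^1$, so
that $m^0<m^1$. The pressures of $\G_n$ are smooth convex functions of $\delta$
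which converge to $\Pi$. Hence there are $\delta_n\to0$ such that, for $n$
large,
\begin{equation}\label{eq:mid}
\sum_{e\in\Lambda_1}\mathbf P_{n,\delta_n}[\omega_e=1]=\tfrac12(m^0+m^1).
\end{equation}
Let $\nu$ be a subsequential limit. By Proposition~\ref{prop:finite}, all its
loops are finite, so it satisfies \eqref{eq:four}.

\medbreak\noindent
\emph{Claim: $\nu=\frac12(\phi^0+\phi^1)$.}
Let $I_0$ be the event that there is no infinite cluster, and $I_1$ the event
that there is no infinite dual cluster. Then $\nu[I_0\cup I_1]=1$. Let $D_R$ be
the set of vertices whose cluster is contained in $[-R,R]^2$. Under
$\mathbf P_{n,\delta_n}$ with $n$ large, condition on $D_R$. By Euler's formula,
the configuration on the subgraph induced by $D_R$ then has the free
random-cluster law with weights $x_ee^{\delta_n}$. Letting $n\to\infty$, we get
for a local event $E$ and $r$ large,
\[
\nu\big[E,\ \mathbb V\cap[-r,r]^2\subset D_R\big]
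=\nu\big[\phi^0_{D_R}[E]\,\one_{\mathbb V\cap[-r,r]^2\subset D_R}\big].
\]
Letting $R\to\infty$ and then $r\to\infty$ gives
$\nu[E\cap I_0]=\nu[I_0]\phi^0[E]$. By duality,
$\nu[E\cap I_1]=\nu[I_1]\phi^1[E]$. The event $I_0^c$ is almost surely contained
in $I_1$, and it is trivial under $\phi^1$. So $\nu$ is a convex combination of
$\phi^0$ and $\phi^1$, and \eqref{eq:mid} fixes the coefficients.
\hfill$\diamond$

\medbreak
Choose an edge $e$ with $\phi^0[\omega_e]<\phi^1[\omega_e]$. Let $a,b$ be the
corners entering and leaving $e$ at one of its endpoints, and set
$X=\one_{a\not\sim b}$. By \eqref{eq:switch}, and since loops are finite,
$X=\omega_e\one_{\mathcal A_e}$. So $X$ is increasing. By \eqref{eq:edge},
\[
\phi^i[X]=p_e\,\phi^i[\mathcal A_e],\qquad
\phi^i[\omega_e]=p'_e+(p_e-p'_e)\,\phi^i[\mathcal A_e],
\]
and therefore $\phi^0[X]<\phi^1[X]$. The claim, together with the FKG inequality
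for $\phi^0$ and $\phi^1$, gives for every $z\in\Z^2$
\[
\mathrm{Cov}_\nu(X,X\circ T_z)\ge\tfrac14\big(\phi^1[X]-\phi^0[X]\big)^2>0.
\]
On the other hand, apply \eqref{eq:four} to $a,b,T_za,T_zb$. Its right-hand side
tends to $0$ as $|z|\to\infty$, because loops are finite. Hence
\[
\limsup_{|z|\to\infty}\nu[a\sim b,\ T_za\sim T_zb]\le\nu[a\sim b]^2 .
\]
This says that $\limsup_{|z|\to\infty}\mathrm{Cov}_\nu(X,X\circ T_z)\le0$, which
is a contradiction. \qed

\subsection{Proof of {\bf P3} and {\bf P4}}

Write $\phi_\beta$ for the unique measure. It is weakly continuous in $\beta$.
Since its loops are finite, each correlation $\la ab\ra$ is continuous in
$\beta$, and so is
\[
S_\beta(r)=\max_a\sum_{b:\ r\le|b-a|\le6r}\la ab\ra .
\]

\begin{lemma}[Finite-size criterion]\label{lem:simon}
There are $c_0,r_0>0$, depending only on $\G$, such that if $S_\beta(r)\le c_0$
for some $r\ge r_0$, then $\la ab\ra\le2^{-\lfloor|a-b|/4r\rfloor}$ for all
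corners $a,b$.
\end{lemma}

\begin{proof}
Squaring \eqref{eq:four} gives
\[
\la a_1a_2a_3a_4\ra\le3\big(\la a_1a_2\ra\la a_3a_4\ra
+\la a_1a_3\ra\la a_2a_4\ra+\la a_1a_4\ra\la a_2a_3\ra\big).
\]
Let $|a-b|\ge4r$. Let $K_1$ and $K_2$ be the sets of corners whose distance to
$a$ lies in $[r,2r)$ and in $[3r,4r)$ respectively. Each has at most $Cr^2$
elements, and a loop through $a$ and $b$ contains at least $cr$ corners of each.
Here $c$ and $C$ depend only on $\G$. Therefore
\begin{align*}
c^2r^2\la ab\ra
&\le\sum_{a'\in K_1,\ a''\in K_2}\la a\,b\,a'a''\ra\\
&\le3\sum_{a'\in K_1,\ a''\in K_2}\big(\la ab\ra\la a'a''\ra
+\la aa'\ra\la a''b\ra+\la aa''\ra\la a'b\ra\big)\\
&\le9Cr^2S_\beta(r)\max_{|a'-a|\le4r}\la a'b\ra .
\end{align*}
In the last line we used that the mutual distances between $a$, $a'$ and $a''$
lie in $[r,6r]$. Take $c_0=c^2/(18C)$ and iterate.
\end{proof}

We claim that
\begin{equation}\label{eq:crit}
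S_{\beta_c}(r)\ge c_0\qquad\text{for every }r\ge r_0.
\end{equation}
If not, Lemma~\ref{lem:simon} applies with the same $r$ to all $\beta$ in a
neighborhood of $\beta_c$. On this neighborhood, the probability that a given
vertex or face is surrounded by a loop of diameter at least $n$ tends to $0$
uniformly, by a union bound over pairs of corners. The probability that it is
surrounded by no loop is then a uniform limit of continuous functions of
$\beta$. So the probability that a vertex is in an infinite cluster, and the
probability that a face is in an infinite dual cluster, are continuous at
$\beta_c$.

Moreover, at $\beta_c$ only finitely many loops surround $o$, so there is an
infinite cluster or an infinite dual cluster. In the first case, there is also
an infinite cluster for some $\beta<\beta_c$, contrary to the definition of
$\beta_c$. In the second case, there is an infinite dual cluster for some
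$\beta>\beta_c$, contrary to non-coexistence. This proves \eqref{eq:crit}.

Corners on the same loop have connected vertices. By \eqref{eq:crit},
periodicity and the FKG inequality,
\[
\sum_{u:\ r-C\le|u-o|\le6r+C}\phi_{\beta_c}[o\lr u]\ge c
\qquad\text{for every }r\ge r_0 .
\]
Summing over $r=7^j$ gives {\bf P3}. Taking the largest term for $r=n+C$ gives
{\bf P4}. \qed

\subsection{Proof of {\bf P1} and {\bf P5}}

Duminil-Copin and Tassion \cite[Theorem 2, Corollaries 3 and 4, Section
1.4]{DT} proved the following for a square-symmetric lattice with constant
weights and $q\ge1$. At the critical point, either the free and wired measures
differ, or the box-crossing property {\bf P5} holds and there is no infinite
cluster. For $q=4$, the first alternative is excluded by {\bf P2}. \qed

\begin{remark}
The box-crossing property also excludes an infinite dual cluster, and duality
maps the critical point of $\G$ to that of $\G^*$ \cite[Theorem 1.4]{DRT}. So
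{\bf P1} holds as well on the duals of square-symmetric lattices. For instance,
it holds on the Union Jack lattice and on the square-octagon lattice.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:Potts}}

The coupling between the Potts and random-cluster models \cite[Chapters 1 and
4]{Gri} gives, for an edge $e=uv$,
\[
\mu^0_\beta[\sigma_u=\sigma_v]=\phi^0_\beta[\omega_e]/p_e,\qquad
\mu^{(i)}_\beta[\sigma_u=\sigma_v]=\phi^1_\beta[\omega_e]/p_e .
\]
Item (i) thus follows from {\bf P2} and the one-sided continuity of
$\phi^0_\beta$ and $\phi^1_\beta$. The coupling also gives
\[
\mu^0_\beta[\sigma_o=\sigma_u]-\tfrac14=\tfrac34\,\phi^0_\beta[o\lr u],\qquad
\mu^{(i)}_\beta[\sigma_o=i]-\tfrac14=\tfrac34\,\phi^1_\beta[o\lr\infty].
\]
Items (ii) and (iii) therefore follow from {\bf P3} and {\bf P1}. \qed

\end{document}
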